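\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\let\mc\mathcal
\let\on\operatorname
\let\ox\otimes
\let\si\sigma
\let\le\leqslant
\let\ge\geqslant
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\LL{{\mathbb L}}
\def\Oc{{\mc O}}
\def\Lc{{\mc L}}
\def\Vc{{\mc V}}
\def\Rc{{\mc R}}
\def\Nc{{\mc N}}
\def\Hc{{\mc H}}
\def\Bc{{\mc B}}
\def\Cc{{\mc C}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\begin{document}

\title[qKZ Connections with Root-of-Unity Step and Hodge Theory]
{Monodromy of qKZ Connections with Root-of-Unity Step and Hodge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

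\begin{abstract}
Consider the qKZ connection of a simple module over the affine Hecke algebra of $GL_n$. Suppose that the step is a primitive $k$-th root of unity, and that the Hecke parameter $\tau\ne\pm1$ and the weights of the module are $k$-th roots of unity. We prove that the connection is the exponential of a Higgs field. The Higgs field is that of the variation of Hodge structure whose monodromy is the same module, up to a Galois conjugation. It follows that the connection has a canonical filtration whose ranks are Hodge numbers, and that it has a basis of rational flat sections exactly when the braid group representation is unitary. This answers a question of Tarasov and Varchenko.
\end{abstract}

\maketitle

{\leftskip3pc \rightskip\leftskip \parindent0pt \Small
{\it Key words\/}: qKZ connection, root of unity, affine Hecke algebra, Hodge filtration, Higgs bundle

{\it MSC 2020\/}: 81R50, 39A13, 20C08, 14D07
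\par}

{\small\tableofcontents\par}

\section{Introduction}

Let $(K_m(z;p))$, $m=1,\dots,n$, be a qKZ discrete flat connection with multiplicative step $p$. When $p=\zeta$ is a primitive $k$-th root of unity, it has commuting {\it monodromy operators}
\[
\tilde K_m(z)=K_m(\zeta^{k-1}z_m;\zeta)\cdots K_m(\zeta z_m;\zeta)\,K_m(z;\zeta).
\]
Here and below only the shifted arguments are displayed.

Tarasov and Varchenko \cite{TV} obtain eigenvectors of these operators from Bethe ansatz equations in which all parameters are raised to the $k$-th power. If the parameters are themselves $k$-th roots of unity, the equations become $1=1$ and the eigenvalues become $1$. For this case, \cite{TV} constructs Laurent-polynomial flat sections and predicts their rank in an example. It asks whether this rank comes from a ``Frobenius filtration'', as it does in finite characteristic.

We determine the whole connection in this case, for every simple module of the affine Hecke algebra. The answer is given by complex Hodge theory.

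\smallskip
A module $M$ over the affine Hecke algebra $\Hc_n(\tau)$ gives two objects. The first is Cherednik's qKZ connection with fiber $M$, an explicit product of $R$-matrices. The second is a local system on the space $\Cc$ of $n$ unordered distinct points of $\C^\times$.

Let $M$ be simple. Assume that $\tau\ne\pm1$ and the weights of $M$ are $k$-th roots of unity. Choose an automorphism $\iota$ of $\C$ with $\iota(\zeta)=e^{-2\pi i/k}$, and let $M^\iota$ be the conjugate module. For $\zeta=e^{-2\pi i/k}$ we have $M^\iota=M$. The local system $M^\iota$ carries a polarized complex variation of Hodge structure, unique up to a shift. Let $(E=\bigoplus_a E^a,\theta)$ be its Higgs bundle, pulled back by the covering
\[
\pi:U=\{z\in(\C^\times)^n\mid z_i^k\ne z_j^k\ \text{for}\ i\ne j\}\to\Cc,
\qquad z\mapsto\{z_1^k,\dots,z_n^k\}.
\]
Let $\theta_m$ be the value of $\theta$ on the vector field $z_m\partial/\partial z_m$.

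\begin{thm}
\label{thm intro}
There is an isomorphism of algebraic vector bundles $\bar g:M\ox\Oc_U\to E$ such that
\[
\bar g(\zeta z_m)\,K_m(z;\zeta)\,\bar g(z)^{-1}=\exp(-\theta_m),\qquad
\bar g\,\tilde K_m\,\bar g^{-1}=\exp(-k\theta_m)
\]
for $m=1,\dots,n$.
\end{thm}

Thus the Higgs bundle that Simpson's correspondence assigns to $M^\iota$ is computed by multiplying $R$-matrices. We prove a stronger statement, Theorem \ref{thm main}: the qKZ connection with formal step $p=\zeta e^h$ is the Rees module of the Hodge filtration. The consequences are as follows.
\begin{itemize}
\item The qKZ connection has a canonical Frobenius filtration. The ranks of its graded pieces are the Hodge numbers of $M^\iota$, and the monodromy operators induce the Kodaira--Spencer maps between them.
\item The qKZ equations have a basis of rational solutions if and only if $M^\iota$ is unitary.
\item The braid group acts on $M$ through a finite group if and only if the monodromy operators are trivial for every primitive $k$-th root $\zeta$.
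\item The rank predicted in \cite[Example 6.1]{TV} is correct. In the nonresonant case it is a Hodge number, and the Laurent-polynomial sections span the first step of the Frobenius filtration.
\end{itemize}

The theorem applies to all composition factors of all weight subspaces of the $n$-th tensor power of the two-dimensional $U_q(\mathfrak{sl}_2)$-module, with $\tau=q^2$. Tensor products of Verma modules with arbitrary highest weights are not Hecke modules and are not treated here. The value $\tau=-1$ is not covered by Theorem \ref{thm intro}.

\subsection{Motivating Example}

Let $n=2$ and
\[
K_1(z;\zeta)=\frac1{q^2-u}\begin{pmatrix}\kappa&0\\0&1\end{pmatrix}
\begin{pmatrix}q(1-u)&q^2-1\\u(q^2-1)&q(1-u)\end{pmatrix},\qquad u=z_1/z_2 .
\]
Let $q^k=1$, $q^2=\zeta^c$, $\kappa=\zeta^bq^2$, with $0<b,c<k$, $\ 2c\ne k$ and $k\nmid 2c+b$. Up to a twist of rank one, $M^\iota$ is the cohomology of the forms
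\[
t^{b/k}(t-Z_1)^{c/k}(t-Z_2)^{c/k}\,\omega ,
\]
where $\omega$ is a rational one-form in $t$. Its Hodge numbers are $d$ and $2-d$, where $d=\lfloor(2c+b)/k\rfloor$. So the product $\tilde K_1$ of $k$ noncommuting matrices is the identity if $d=0$ or $d=2$. If $d=1$, it is a Jordan block for generic $z$.

\bigskip
The paper is arranged as follows.
\begin{itemize}
\item {\bf Sections \ref{sec 2} and \ref{sec 3}:} We define the two objects and state the main theorem.
\item {\bf Section \ref{sec 4}:} We show that the logarithm of the $k$-step transport at $p=\zeta e^h$ is a differential connection with monodromy $M^\iota$.
\item {\bf Section \ref{sec 5}:} We show that the qKZ lattice in this connection is the Rees lattice. The qKZ bundle is trivial, so its quotients have nonnegative degree. Higgs subbundles of $E$ have nonpositive degree. A local estimate at the poles of the $R$-matrices allows us to compare the two degrees.
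\item {\bf Section \ref{sec 6}:} We derive the consequences listed above.
\end{itemize}

The model for our result is Katz's theorem \cite{Kz} relating the $p$-curvature of a Gauss--Manin connection to the Kodaira--Spencer map. Varchenko and Vologodsky \cite{VV} used it to find all solutions of the first nontrivial KZ system in characteristic $p$. Here the characteristic is zero, $k$ need not be prime, and no integral representation is used.

Local equivalences between unipotent $q$-connections and Higgs modules are known, see \cite{GLQ,MT}. They are $q$-analogs of the correspondence of Ogus and Vologodsky \cite{OV}, and the descent in Section \ref{sec descent} is an elementary form of them. They do not say which Higgs bundle belongs to a given connection. The comparison of two lattices by stability goes back to Langton \cite{La}, and its use together with Frobenius pullback goes back to \cite{OV}.

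The papers \cite{EV,KS} concern the spectra of $p$-curvature and of monodromy operators. In our setting the spectrum is trivial. Varchenko \cite{V} obtains the KZ connection as a first-order limit when $p\to\zeta$ and $q\to1$. Here $q$ stays at a nontrivial root of unity, and in general the $k$-step transport does not tend to the identity. Hodge structures on quantum representations of braid groups are constructed by rigidity in \cite{Go}.

\section{Discrete qKZ connection}
\label{sec 2}

\subsection{Affine Hecke algebra}

Let $n\ge2$. Choose a base point $0<Z_1<\dots<Z_n$ of $\Cc$. Let $T_i\in\pi_1(\Cc)$ be the counterclockwise half-turn of $Z_i$ and $Z_{i+1}$. Let $X_m$ be the loop in which $Z_m$ runs counterclockwise around a circle centered at $0$. The $T_i$ satisfy the braid relations, the $X_m$ commute, and
\[
T_iX_iT_i=X_{i+1},\qquad T_iX_m=X_mT_i\quad(m\ne i,i+1).
\]
The algebra $\Hc_n(\tau)$ is the quotient of $\C[\pi_1(\Cc)]$ by the relations $(T_i-1)(T_i+\tau)=0$. All modules are finite-dimensional.

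A {\it weight} of a module is a joint eigenvalue of $X_1,\dots,X_n$. The multiset of weights is the {\it formal character}. Write $X^y=\prod_m X_m^{y_m}$ for $y\in\Z^n$, and call $y$ {\it decreasing} if $y_1>\dots>y_n$. Let $\mu_k$ be the group of $k$-th roots of unity. We use three facts.
\begin{itemize}
\item[(A1)] The algebra $\Hc_n(\tau)$ is a finite module over its center, which consists of the symmetric Laurent polynomials in the $\tau^{1-m}X_m$; see \cite{Lu}.
\item[(A2)] For $\tau\ne1$, the formal characters of the simple modules are linearly independent; see \cite{Gr,Vz}.
\item[(A3)] If the eigenvalues of $X^y$ lie in $\mu_k$ for all decreasing $y$, then all weights lie in $\mu_k^n$, and the traces of these $X^y$ determine the formal character. Indeed, decreasing vectors generate $\Z^n$ and meet every class modulo $k$.
\end{itemize}

We call $M$ {\it $k$-admissible} if $\tau\in\mu_k$, $\tau\ne\pm1$, and all weights of $M$ lie in $\mu_k^n$. By (A2), for a simple $k$-admissible $M$ the module $M^\iota$ over $\Hc_n(\iota\tau)$ depends only on $\zeta$, and not on the choice of $\iota$.

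\subsection{The connection}

Set $\Omega=X_1T_1\cdots T_{n-1}$ and
\[
R_i(u)=\frac{\tau T_i^{-1}-uT_i}{\tau-u}\,.
\]
Then $R_i(0)=T_i^{-1}$, $R_i(1)=1$, $R_i(\infty)=T_i$, and $R_i(u)^{-1}=R_i(u^{-1})$. The qKZ connection with fiber $M$ is given by
\[
K_m(z;p)=R_{m-1}\Bigl(\frac{pz_m}{z_{m-1}}\Bigr)\cdots R_1\Bigl(\frac{pz_m}{z_1}\Bigr)\,\Omega\,
R_{n-1}\Bigl(\frac{z_m}{z_n}\Bigr)\cdots R_m\Bigl(\frac{z_m}{z_{m+1}}\Bigr).
\]
On $M$-valued functions consider the operators
\[
(\si_mf)(z)=K_m(z;p)^{-1}f(pz_m),\qquad
(s_if)(z)=R_i(z_{i+1}/z_i)\,f(\dots,z_{i+1},z_i,\dots).
\]
They define an action of the group $S_n\ltimes\Z^n$, see \cite{Ch}. In particular, the $\si_m$ commute and are permuted by $S_n$. Flat sections are the functions fixed by all $\si_m$. At $p=\zeta$ the operator $\si_m^k$ is multiplication by $\tilde K_m^{-1}$.

The formulas give the following properties.
\begin{itemize}
\item[(K1)] The matrix $K_1$ does not depend on $p$. It has simple poles on the divisors $z_1=\tau z_j$, its inverse has simple poles on $z_1=\tau^{-1}z_j$, and there are no other poles.
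\item[(K2)] We have $K_m\to X_m$ when all ratios $z_i/z_{i+1}$ tend to $0$. Also $K_1|_{z_1=0}=X_1$, and $K_1|_{z_1=\infty}$ is a constant matrix conjugate to $X_n$.
\item[(K3)] The matrix of $\si_1\si_2$ has no $R$-matrix factor depending on $z_1/z_2$. Indeed, the Yang--Baxter equation gives
\[
K_2(pz_1)K_1(z)=\Omega^2R_{n-2}\bigl(\tfrac{z_1}{z_n}\bigr)\cdots R_1\bigl(\tfrac{z_1}{z_3}\bigr)\,
R_{n-1}\bigl(\tfrac{z_2}{z_n}\bigr)\cdots R_2\bigl(\tfrac{z_2}{z_3}\bigr).
\]
\end{itemize}

\subsection{Tensor powers of the two-dimensional module}
\label{sec chain}

Let $\C^2$ have the basis $v,fv$, and let $\tau=q^2$. On $(\C^2)^{\ox n}$ let $T_i$ act in the factors $i,i+1$. It fixes $v\ox v$ and $fv\ox fv$, and it has the matrix
$\left(\begin{smallmatrix}1-q^2&q\\q&0\end{smallmatrix}\right)$
on the vectors $fv\ox v$, $v\ox fv$. Let $\Omega$ move the last factor to the first place and apply $\on{diag}(1,\kappa)$ to it.

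Then $(K_m)$ is the connection of \cite[Section 4.3]{TV} with $\Lambda_1=\dots=\Lambda_n=1$, on the tensor product of the two-dimensional quotients of the Verma modules. The $X_m$ are triangular in the basis $f^{r_1}v\ox\dots\ox f^{r_n}v$. The diagonal entries are
\beq
\label{weights}
\kappa^{r_m}\,q^{\,\#\{j<m\,\mid\, r_j\ne r_m\}\,-\,\#\{j>m\,\mid\, r_j\ne r_m\}}.
\eeq
So this module and its subquotients are $k$-admissible if $q^k=\kappa^k=1$ and $q^4\ne1$.

\section{Higgs bundle of a Hecke module}
\label{sec 3}

\subsection{Variations of Hodge structure}

A polarized complex variation of Hodge structure is a flat bundle $(\Vc,\nabla)$ with a flat Hermitian form and a smooth orthogonal decomposition $\Vc=\bigoplus_aH^a$. The form is definite of sign $(-1)^a$ on $H^a$. The subbundles $F^a=\bigoplus_{b\ge a}H^b$ are holomorphic and satisfy $\nabla F^a\subset F^{a-1}\ox\Omega^1$. The Higgs bundle is $E=\bigoplus_a E^a$, where $E^a=F^a/F^{a+1}\cong H^a$, with the field $\theta$ induced by $\nabla$.

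On a smooth quasi-projective variety we give $\Vc$ its algebraic structure with regular singularities \cite{D1}. The $F^a$ are then algebraic subbundles \cite{De,SS}.

Suppose the base is a punctured projective curve and the local monodromies are quasi-unipotent. For real $u$, let $\Vc^{(u)}$ be the logarithmic extension whose residues have eigenvalues in $[u,u+1)$. It induces an extension $E^{(u)}$ of $E$. The following is Simpson's Chern--Weil formula \cite[Section 6]{S1}, combined with the norm estimates \cite{SS}.

\begin{prop}
\label{prop degree}
Let $N=\bigoplus_a N^a\subset E$ be a $\theta$-invariant algebraic subbundle. Then
\[
\on{pardeg}N:=\int_{-1}^0\deg\bigl(N\cap E^{(u)}\bigr)\,du\;\le\;0 .
\]
If equality holds, the subbundle $\bigoplus_a N^a\subset\bigoplus_a H^a=\Vc$ is flat.
\end{prop}

\begin{lem}
\label{lem vhs}
Let $M$ be simple and $k$-admissible. Then the local system $M^\iota$ on $\Cc$ carries a polarized complex variation of Hodge structure, unique up to a shift of the grading.
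\end{lem}

\begin{proof}
This is Simpson's rigidity argument. A simple local system has a tame pure imaginary pluriharmonic metric, unique up to a constant \cite{Mo}. Let $(E,\theta)$ be its Higgs bundle. For $|u|=1$, the pair $(E,u\theta)$ with the same metric defines a local system $M_u$.

The local monodromies $T_i$, $X_1$, $X_n^{-1}$ at the boundary of $\Cc$ in $(\PP^1)^n/S_n$ are quasi-unipotent. Hence so are the local monodromies on all curves \cite{Ka}. By the table in \cite[p.~720]{S1}, the residues of $\theta$ are nilpotent, and the conjugacy classes of the local monodromies of $M_u$ do not depend on $u$.

This applies to $T_i$ and to $X^y$ with decreasing $y$. So $M_u$ is an $\Hc_n(\iota\tau)$-module, and $M_u\cong M^\iota$ by (A2) and (A3). Uniqueness of the metric gives $(E,u\theta)\cong(E,\theta)$ for all $u$. This yields the Hodge decomposition as in \cite[Section 4]{S2}. For uniqueness see \cite[Proposition 1.13]{D2}.
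\end{proof}

\subsection{Rees module}

The map $\pi:U\to\Cc$ is a Galois covering with group $G=S_n\ltimes\mu_k^n$. From now on $\Vc,F^a,E,\theta$ denote the pullbacks to $U$ of the variation of Lemma \ref{lem vhs}, and also their modules of sections. Let $\nabla_m$ be the covariant derivative along $z_m\partial/\partial z_m$. Let $\rho_m\in G$ act by $z_m\mapsto\zeta z_m$.

For a ring $D$ we write $D((h))=D[[h]][h^{-1}]$. Put
\[
\Oc=\Oc(U)[[h]],\qquad p=\zeta e^h.
\]
By (K1) and the analogous statement for the $R_i$, the operators $\si_m^{\pm1}$ and $s_i$ act on $M\ox\Oc$. The {\it Rees module}
\[
\Rc=\Bigl\{\sum_j h^jv_j\in\Vc((h))\ \Big|\ v_j\in F^{-j}\Bigr\}
\]
is a projective $\Oc$-module. It is stable under $G$ and under the operators $h\nabla_m$. We have $\Rc/h\Rc=E$, and $h\nabla_m$ reduces to the nilpotent operator $\theta_m$. Therefore the operators
\beq
\label{sigma}
\si_m=\rho_m\exp(h\nabla_m)
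\eeq
act on $\Rc$. They form a discrete flat connection with step $p$.

\begin{thm}
\label{thm main}
Let $M$ be simple and $k$-admissible. There is an isomorphism of $\Oc$-modules $g:M\ox\Oc\to\Rc$ that commutes with $\si_1,\dots,\si_n$ and with $S_n$. It is unique up to a factor in $\C[[h]]^\times$.
\end{thm}

Theorem \ref{thm intro} is the reduction of Theorem \ref{thm main} modulo $h$.

For uniqueness, note that an automorphism of $\Rc$ commuting with the $\si_m$ commutes with $\nabla_m=(kh)^{-1}\log\si_m^k$, and hence with $\rho_m$. If it also commutes with $S_n$, it is an endomorphism of the simple local system $M^\iota\ox\C((h))$, so it is a scalar. Existence is proved in Sections \ref{sec 4} and \ref{sec 5}.

\section{Differential connection near a root of unity}
\label{sec 4}

In this section $M$ is $k$-admissible, $\tau=\zeta^c$ with $0<c<k$, and $\delta_m=\si_m^k-1$.

\subsection{Local models}

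\begin{lem}
\label{lem model}
Let $D$ be a discrete valuation ring with fraction field $\F$. Let $\Lc$ be an $\F[[h]]$-lattice in $M\ox\F((h))$. Then $L=\Lc\cap\bigl(M\ox D((h))\bigr)$ is a free $D[[h]]$-module. Any basis of $L$ is a basis of $\Lc$ and of $M\ox D((h))$.
\end{lem}

\begin{proof}
The module $L$ lies between $h^aM\ox D[[h]]$ and $h^{-a}M\ox D[[h]]$ for some $a$, so it is finitely generated. The quotient $L/hL$ embeds in $\Lc/h\Lc$, so it is free over $D$. Hence $L$ is free, of rank $\dim M$. Then $L/hL$ spans $\Lc/h\Lc$, and Nakayama's lemma finishes the proof.
\end{proof}

We call $L$ the {\it local model} of $\Lc$. We use it, after extension of scalars, for completed local rings of divisors and of points on curves. We also use it with a root of $h$ in place of $h$.

Near the divisor $z_1=\zeta^iz_j$, put $x=\log(z_1/\zeta^iz_j)$. Define $d_\pm\in\{0,\dots,k-1\}$ and $\beta_i$ by
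\[
d_\pm\equiv\pm c-i\pmod k,\qquad \beta_i=(d_--d_+)/k .
\]
Since $2c\ne k$, we have
\beq
\label{beta}
0<|\beta_i|<1,\qquad \beta_i\equiv\beta_0=1-\frac{2c}k\pmod{\Z},\qquad\sum_{i=0}^{k-1}\beta_i=0 .
\eeq

Write $(\si_1^kf)(z)=B^{-1}f(p^kz_1)$, where $B=K_1(p^{k-1}z_1)\cdots K_1(z)$. By (K1), exactly one factor of $B$ has a pole near the divisor, and exactly one factor has an inverse with a pole there. So $(x+d_+h)B$ and $(x+d_-h)B^{-1}$ are regular.

Suppose that $\Lc$ is stable under $\si_1^{\pm k}$ and under $h^{-\nu}\delta_1$, where $0\le\nu\le1$. In a basis of the local model we then have
\beq
\label{BA}
B=1+\frac{h^\nu A}{x+d_+h}\,,\qquad B^{-1}=1+\frac{h^\nu A'}{x+d_-h}\,,
\eeq
with matrices $A,A'$ that are regular in $x$ and $h$. Multiplying the two expressions gives
\[
(x+d_-h)A+(x+d_+h)A'+h^\nu AA'=0 .
\]
Let $\bar A,\bar A'$ be the values at $x=h=0$. If $\nu>0$, setting $h=0$ gives $\bar A'=-\bar A$. Now set $x=-d_+h$ and divide by $h^\nu$. We obtain
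\beq
\label{A2}
\bar A^2=0\quad\text{if }0<\nu<1,\qquad\qquad \bar A(\bar A-k\beta_i)=0\quad\text{if }\nu=1.
\eeq

Consider the divisor $z_1=z_2$, and suppose that $\Lc$ is $s_1$-stable. Since $R_1(1)=1$, the operator $s_1$ acts trivially on $L/xL$. By averaging, $L$ has an $s_1$-invariant basis.

\subsection{Growth of the iterated transport}

\begin{prop}
\label{prop bound}
There is an integer $a$ such that $\delta_m^j(M\ox\Oc)\subset h^{j-a}M\ox\Oc$ for all $j$ and $m$.
\end{prop}

\begin{proof}
We first work over $\F((h))$, where $\F=\C(z)$, and use the Newton polygon of a cyclic vector as in \cite[Chapter 6]{Ke}. For $f\in\F[[h]]$ we have
\[
\delta_1(fv)=f(p^kz_1)\,\delta_1v+\bigl(f(p^kz_1)-f\bigr)v,
\]
and the last coefficient is divisible by $h$. For $v$ in a basis of $M$, let $\delta_1^dv=\sum_{i<d}a_i\delta_1^iv$ be the first linear relation among the vectors $\delta_1^iv$. Set
\[
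\nu_v=\min\Bigl(1,\ \min_i\frac{\on{ord}_ha_i}{d-i}\Bigr),\qquad\nu=\min_v\nu_v .
\]
Adjoin a root $\varepsilon$ of $h$ such that all $h^{\nu_v}$ are powers of $\varepsilon$.

The $\F[[\varepsilon]]$-span of the vectors $(h^{-\nu_v}\delta_1)^iv$, $i<d$, is stable under $h^{-\nu_v}\delta_1$. If $\nu_v<1$, the operator induced modulo $\varepsilon$ is $\F$-linear, and its matrix is a nonnilpotent companion matrix. So the powers of $h^{-\nu}\delta_1$ are bounded, and for $\nu<1$ they do not tend to zero. As $\delta_1$ preserves $M\ox\F[[h]]$, we get $\nu\ge0$. By symmetry the same statements hold for every $\delta_m$. It remains to prove that $\nu=1$.

\smallskip
Suppose $\nu<1$. Let $\Lc$ be the $\F[[\varepsilon]]$-span of the images of $M$ under all monomials in the commuting operators $h^{-\nu}\delta_m$. This is a lattice, stable under these operators and under $S_n\ltimes\Z^n$. The operators $h^{-\nu}\delta_m$ induce commuting $\F$-linear operators $\Theta_m$ on $\Lc/\varepsilon\Lc$, and $\Theta_1$ is not nilpotent.

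Let $\chi$ be the characteristic polynomial of $\Theta_1$. Its coefficients are invariant under the substitutions $z_m\mapsto\zeta z_m$ and under permutations of $z_2,\dots,z_n$. We claim that they have no poles on $(\PP^1)^n$.

At a prime divisor not of the form $z_1=\zeta^iz_j$, the matrix $B^{-1}$ is regular. So $h^{-\nu}\delta_1$ preserves the local model, and $\chi$ is regular.

By the symmetries of $\chi$, it remains to treat the divisor $z_1=z_2$. Take an $s_1$-invariant basis of the local model. The matrices of $\Theta_1$ and $\Theta_2$ are exchanged by $x\mapsto-x$. By \eqref{BA} they have at most simple poles, with residues $\bar A'$ and $-\bar A'$. So $\Theta_1+\Theta_2$ is regular. The product $\Theta_1\Theta_2$ is even in $x$, and it is regular too:
\begin{itemize}
\item if $\nu>0$, its coefficient of $x^{-2}$ vanishes by \eqref{A2};
\item if $\nu=0$, the product $(1+\Theta_1)(1+\Theta_2)$ is regular by (K3).
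\end{itemize}
Since $\Theta_1^2-(\Theta_1+\Theta_2)\Theta_1+\Theta_1\Theta_2=0$, the eigenvalues of $\Theta_1$ are integral over the local ring. The claim follows.

Thus $\chi$ has constant coefficients. Let $L$ be the local model at $z_1=0$. By (K2), the operator $\delta_1$ acts on $L/z_1L$ as $X_1^{-k}-1$, which is nilpotent. Hence $\Theta_1$ is nilpotent, a contradiction.
\end{proof}

\subsection{Descent}
\label{sec descent}

From now on $\Lc$ is the $\Oc$-span of the images of $M$ under all monomials in the operators $\delta_m/h$. By Proposition \ref{prop bound}, it is a finitely generated $\Oc$-module with $\Lc[h^{-1}]=M\ox\Oc[h^{-1}]$. It is stable under $S_n\ltimes\Z^n$, and $\si_m^k\equiv1$ modulo $h$ on $\Lc$. Define
\[
\nabla_m=\frac1{kh}\log\si_m^k,\qquad \rho_m=\si_m\exp(-h\nabla_m).
\]
The $\nabla_m$ commute and satisfy the Leibniz rule for $z_m\partial/\partial z_m$. The operator $\rho_m$ covers the substitution $z_m\mapsto\zeta z_m$ and satisfies $\rho_m^k=1$. The $\rho_m$ and the $s_i$ define an action of $G$ that preserves the connection $\nabla$.

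So each $\Lc/h^j\Lc$ is a vector bundle with a flat connection, and it descends to $\Cc$. The monodromy of these connections is a representation of $\pi_1(\Cc)$ on a free $\C[[h]]$-module $\LL$ of rank $\dim M$.

\subsection{Normal forms}

A {\it $z_1$-line} is obtained by fixing general values of $z_2,\dots,z_n$.

\begin{lem}
\label{lem gamma}
On a $z_1$-line, let $L$ be the local model of $\Lc$ at the point $z_1=\zeta^iz_j$. There are a series $\gamma\in1+(h/x)\,\C[[h/x]]$ and a basis of $L$ such that each basis vector $v$ satisfies either $\nabla v=0$ or $\nabla(x^{\beta_i}\gamma v)=0$.
\end{lem}

\begin{proof}
Put $u=x+d_+h$ and $d=k\beta_i$. By \eqref{BA} with $\nu=1$, we have $B=1+hA/u$. We look for a matrix $Y(u)$ over $\C[[u,h]]$ with $Y(0)=1$, and a matrix $A_0$ over $\C[[h]]$, such that
\[
(u+hA)\,Y(u)=Y(u+kh)\,(u+hA_0).
\]
Divide by $h$ and compare the coefficients of $h^ju^l$, in the lexicographic order of $(j,l)$. For $l=0$ the equation determines the coefficient of $h^j$ in $A_0$. For $l\ge1$ it expresses $(\on{ad}\bar A-kl)Y_{jl}$ through earlier coefficients, where $Y_{jl}$ is the coefficient of $h^ju^l$ in $Y$. By \eqref{A2}, the eigenvalues of $\on{ad}\bar A$ lie in $\{0,\pm d\}$, and $|d|<k$. So the equation has a solution.

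In the new basis $B=1+hA_0/u$. We have
\[
(u+dh)B^{-1}=u+dh-hA_0+h^2A_0(A_0-d)\,(u+hA_0)^{-1}.
\]
The left-hand side is regular, while the last term expands in negative powers of $u$. Hence $A_0(A_0-d)=0$. After a change of basis over $\C[[h]]$, the matrix $B$ is diagonal with entries $1$ and $(x+d_-h)/(x+d_+h)$.

The equation
\[
f(x+kh)=\frac{x+d_-h}{x+d_+h}\,f(x)
\]
has a formal solution $x^{\beta_i}\gamma$, the Stirling series of a ratio of two gamma functions. Finally, $\si_1^k-1$ is $kh\nabla_1$ times an invertible operator, so sections fixed by $\si_1^k$ are flat.
\end{proof}

Let $y\in\Z^n$ be decreasing or equal to $\pm(1,0,\dots,0)$. Consider the curve $z_m=\xi^{y_m}z_m^0$ with general $z^0$. On this curve $\si^y=\prod_m\si_m^{y_m}$ acts by $f(\xi)\mapsto K_y(\xi)^{-1}f(p\xi)$. By (K2), the matrix $K_y$ is regular and invertible at $\xi=0$, and the eigenvalues of $K_y(0)$ lie in $\mu_k$. For decreasing $y$ we have $K_y(0)=X^y$.

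\begin{lem}
\label{lem end}
On the local model $L$ of $\Lc$ at $\xi=0$, the connection $\nabla$ is logarithmic with nilpotent residue. The monodromy of $\LL$ around $\xi^k=0$ has the eigenvalues $\iota(\lambda)$, where $\lambda$ runs over the eigenvalues of $K_y(0)$ with multiplicities.
\end{lem}

\begin{proof}
The operators $\si^y$, $\nabla_y=\sum_m y_m\nabla_m$ and $\rho^y=\prod_m\rho_m^{y_m}$ preserve $L$. On $L/\xi L$ the operator $\si^y$ acts as $K_y(0)^{-1}$. So $\rho^y$ acts there as its semisimple part, and $h\nabla_y$ as the logarithm of its unipotent part.

Choose a basis of $L$ consisting of eigenvectors of $\rho^y$. If $\rho^yv=\zeta^{-b}v$ with $0\le b<k$, then $\xi^bv$ descends to the disk with coordinate $\xi^k$. In this basis the descended connection is logarithmic, and its residue has the eigenvalues $b/k$. The monodromy of flat sections therefore has the eigenvalues $e^{-2\pi ib/k}=\iota(\zeta^b)$.
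\end{proof}

\subsection{Monodromy of the differential connection}

\begin{prop}
\label{prop generic}
Let $M$ be simple. There is an isomorphism $g:M\ox\Oc[h^{-1}]\to\Vc((h))$ that commutes with $\nabla$ and with $G$.
\end{prop}

\begin{proof}
Regularity of a connection can be checked at general points of the boundary divisors of $U$ in $(\PP^1)^n$, see \cite[II.4.1]{D1}. By symmetry it is enough to use $z_1$-lines. So Lemmas \ref{lem gamma} and \ref{lem end} show that each $\Lc/h^j\Lc$ has regular singularities.

By Lemma \ref{lem gamma} with $i=0$, on $\LL$ we have
\beq
\label{T4}
(T_1^2-1)\bigl(T_1^2-\iota(\tau)^2\bigr)=0 .
\eeq
Take an $s_1$-invariant basis of the local model $L$ along the divisor $z_1=z_2$. By \eqref{BA} and \eqref{A2}, the operator $\nabla_1$ on $L/hL$ has a simple pole, and its residue $-\bar A/k$ has eigenvalues in $\{0,-\beta_0\}$. The matrix of $\nabla_1+\nabla_2$ is even in $x$, hence regular. The other $\nabla_m$ are regular as well.

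The connection thus descends to a logarithmic connection in the coordinate $x^2$, with residue eigenvalues in $\{0,-\beta_0/2\}$. Therefore the eigenvalues of $T_1$ on $\LL/h\LL$ are among $1$ and $e^{\pi i\beta_0}=-\iota(\tau)$. It follows that $(T_1+1)(T_1-\iota(\tau))$ is invertible on $\LL$. By \eqref{T4}, $(T_1-1)(T_1+\iota(\tau))=0$. All $T_i$ are conjugate, so $\LL$ is an $\Hc_n(\iota\tau)$-module.

By Lemma \ref{lem end} and (A3), the modules $\LL[h^{-1}]$ and $M^\iota$ have the same formal character. In particular, the central characters of the composition factors of $\LL[h^{-1}]$ are defined over $\C$. By (A1), these factors come from simple modules over $\C$ by extension of scalars. By (A2), $\LL[h^{-1}]\cong M^\iota\ox\C((h))$.

After multiplication by powers of $h$, this isomorphism and its inverse are defined over $\C[[h]]$. Applying the Riemann--Hilbert correspondence modulo each $h^j$ gives $g$.
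\end{proof}

\section{Comparison of the two lattices}
\label{sec 5}

Let $M$ be simple. By \eqref{sigma}, the map $g$ commutes with the $\si_m$. Multiply it by a power of $h$ so that $g(M\ox\Oc)$ lies in $\Rc$ but not in $h\Rc$. Its reduction
\[
\bar g:M\ox\Oc(U)\to E
\]
is nonzero. We must show that it is an isomorphism. Write $E_{\le a}=\bigoplus_{b\le a}E^b$.

\subsection{Local estimate}

Fix a general $z_1$-line. We extend $\Vc$ to its compactification $\PP^1$ as follows.

At $z_1=0$ and $z_1=\infty$ the monodromy of $\Vc$ is unipotent. There we take the extension $\Vc^{(0)}$, which has nilpotent residue.

At $z_1=\zeta^iz_j$ the space of multivalued flat sections is $W=W_0\oplus W_1$. The local monodromy is $1$ on $W_0$ and $e^{2\pi i\beta_i}$ on $W_1$. There we take the lattice $\Vc_i$ generated by $W_0$ and $x^{-\beta_i}W_1$.

Let $\bar E^a$ be the extension of $E^a$ to $\PP^1$ induced by these lattices.

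\begin{lem}
\label{lem est}
Let $v$ be a local section of the trivial bundle $M\ox\Oc_{\PP^1}$ such that $\bar g(v)\in E_{\le a}$. Then the $E^a$-component of $\bar g(v)$ is a section of $\bar E^a$.
\end{lem}

\begin{proof}
There is nothing to prove at the points of $U$.

At $z_1=0$ or $\infty$, the local model $L$ of Lemma \ref{lem end} and the lattice $\Vc^{(0)}$ both have nilpotent residue. A flat meromorphic map between such lattices has no pole. Apply this modulo each $h^j$ to a suitable multiple of $g$ by a power of $h$. We get $g(v)\in\Vc^{(0)}((h))$. The coefficient of $h^{-a}$ then lies in $F^a\cap\Vc^{(0)}$, as required.

Now consider the point $z_1=\zeta^iz_j$. Put $\lambda=-\beta_0+\on{sign}\beta_0$, so that $0<|\lambda|<1$. Let $\Vc_*$ be the lattice generated by $W_0$ and $x^\lambda W_1$. This frame identifies $\Vc_*$ with $W[[x]]$. In it $\nabla=d+\Lambda\,dx/x$, where $\Lambda$ equals $0$ on $W_0$ and $\lambda$ on $W_1$.

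\smallskip
{\it Step 1. The Hodge filtration on $\Vc_*$.}
Our divisor is $G$-conjugate to $z_1=z_2$, so it is fixed pointwise by a reflection in $G$. This reflection preserves $\Vc_*$ and the $F^a$. Since $T_1$ has the eigenvalues $1$ and $e^{\pi i\beta_0}$, the sections in $W_0$ and in $x^{-\beta_0}W_1$ are invariant under it. As $\lambda+\beta_0=\pm1$, the reflection acts on the fiber $W$ of $\Vc_*$ by $1$ on $W_0$ and by $-1$ on $W_1$.

So the fibers $F^a(0)\subset W$ are compatible with the decomposition $W_0\oplus W_1$. Choose a grading $W=\bigoplus_a W^a$ compatible with this decomposition and such that $F^a(0)=\bigoplus_{b\ge a}W^b$.

We can write $F^a(x)=Y(x)F^a(0)$, where $Y=1+\sum_{l\ge1}Y_l(x)$, the matrix $Y_l$ lowers the degree by $l$, and $Y_l(0)=0$. The operator
\[
\Xi=Y^{-1}(xY'+\Lambda Y)-\Lambda
\]
lowers the degree and vanishes at $x=0$. By Griffiths transversality it is homogeneous of degree $-1$. Thus, with $Y_0=1$,
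\[
xY_l'+[\Lambda,Y_l]=Y_{l-1}\,\Xi .
\]
Since $|\lambda|<1$, the operator $r+\on{ad}\Lambda$ is invertible for all integers $r\ge1$. By induction, $Y_l=O(x^l)$. The same bound then holds for the homogeneous components of $Y^{-1}$.

\smallskip
{\it Step 2. A formula for $g(v)$.}
The map $g$ takes flat sections to flat sections. By Lemma \ref{lem gamma},
\[
g(v)=f_0+\gamma^{-1}x^{-\beta_i}f_1,\qquad f_0\in W_0[[x]]((h)),\quad f_1\in W_1[[x]]((h)).
\]
By \eqref{beta}, the number $-\beta_i$ equals $\lambda$, $\lambda+1$ or $\lambda-1$. In these three cases define the pair $(e,W')$ to be $(0,W)$, $(0,W_0)$, $(1,W_1)$, respectively. Then
\beq
\label{Vi}
\Vc_i=\{x^{-e}f\mid f\in\Vc_*,\ f(0)\in W'\}.
\eeq
Let $\Gamma$ equal $1$ on $W_0$ and $\gamma^{-1}$ on $W_1$. In the frame of $\Vc_*$ we have $g(v)=x^{-e}\Gamma f$, where $f\in W[[x]]((h))$ and $f|_{x=0}\in W'((h))$.

The sections $h^{-b}Yw$ with $w\in W^b$ form a frame of $\Rc$. Let $H$ act on $W^b$ by $h^b$. The coordinate vector of $g(v)$ in this frame is
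\beq
\label{coord}
x^{-e}\,\hat Y\,\Gamma\hat f,\qquad \hat Y=HY^{-1}H^{-1},\quad\hat f=Hf .
\eeq
It lies in $W((x))[[h]]$, and its reduction modulo $h$ is $\bar g(v)$.

\smallskip
{\it Step 3. Factorization.}
The ring $\Bc=\C[[x,h/x]][x/h]$ is, as a vector space, the direct sum of the multiplicatively closed subspaces
\[
\Bc_+=\C[[x,h]][x/h],\qquad\Bc_-=(h/x)\,\C[[h,h/x]].
\]
Note that $\Bc_+\subset\C[[x]]((h))$ and $\Bc_-\subset h\,\C((x))[[h]]$. Setting $x=0$ maps $\Bc_+$ to $\C[[h]]$.

Call a matrix {\it unitriangular} if it equals $1$ plus terms that lower the degree. By Step 1, $\hat Y$ is unitriangular over $\Bc_+$. So $S=\Gamma^{-1}\hat Y\Gamma$ is unitriangular over $\Bc$.

We can write $S=S_-S_+$ with unitriangular $S_\pm$ such that $S_\pm-1$ has entries in $\Bc_\pm$. Indeed, the components of degree $-l$ are found by induction from
\[
S_{-,l}+S_{+,l}=S_l-\sum_{0<r<l}S_{-,r}\,S_{+,l-r}.
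\]
The vector \eqref{coord} equals $x^{-e}(\Gamma S_-)\,S_+\hat f$. The matrix $\Gamma S_-$ has entries in $\C((x))[[h]]$ and is congruent to $1$ modulo $h$. Hence $S_+\hat f$ lies in both $W((x))[[h]]$ and $W[[x]]((h))$, that is, in $W[[x,h]]$. Moreover,
\[
\bar g(v)=x^{-e}u,\qquad u=(S_+\hat f)|_{h=0}\in W[[x]].
\]

The matrix $S_+|_{x=0}$ is unitriangular over $\C[[h]]$. Therefore $\hat f|_{x=0}\in W'[[h]]$, and $u(0)$ is obtained from a vector $w\in W'$ by a unitriangular matrix. If $u$ has no components of degree greater than $a$, then the components of degree $a$ of $u(0)$ and of $w$ coincide. The subspace $W'$ is graded, so this component lies in $W'\cap W^a$. By \eqref{Vi}, the $E^a$-component of $x^{-e}u$ is a section of $\bar E^a$.
\end{proof}

\subsection{Degrees}

Let $N$ be the image of $\bar g$ at the generic point of $U$. It is invariant under $S_n$ and under $\si_m=\rho_m\exp\theta_m$. Since $\si_m^k=\exp(k\theta_m)$, it is invariant under each $\theta_m$, and hence under $G$.

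Let $N^a$ be the projection of $N\cap E_{\le a}$ to $E^a$. Then $\on{gr}N=\bigoplus_aN^a$ is invariant under $\theta$ and $G$, and it has the same rank as $N$.

\begin{lem}
\label{lem pardeg}
On a general $z_1$-line, $\on{pardeg}(\on{gr}N)=\sum_a\deg(N^a\cap\bar E^a)$.
\end{lem}

\begin{proof}
At $0$ and $\infty$ the lattices $\Vc^{(u)}$, $-1<u\le0$, all equal $\Vc^{(0)}$.

Fix $j$. By \eqref{beta}, the numbers $-\beta_i$ take two values $\alpha$ and $\alpha-1$, where $0<\alpha<1$, and the value $\alpha-1$ is taken $k\alpha$ times. At each point $z_1=\zeta^iz_j$, the lattice $\Vc^{(u)}$ is generated by $W_0$ and $x^{\alpha-1}W_1$ for $-1<u\le\alpha-1$. For $\alpha-1<u\le0$ it is generated by $W_0$ and $x^\alpha W_1$.

Passing from the second lattice to the first raises the degree of $\on{gr}N$ by some integer $r$. This integer is the same at all $k$ points, because $\on{gr}N$ is $\rho_1$-invariant. So both sides of the identity receive the contribution $k\alpha r$ from these points.
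\end{proof}

\subsection{Proof of Theorem \ref{thm main}}

On a general $z_1$-line, let $\Nc$ be the image of $M\ox\Oc_{\PP^1}$ in the sheaf of meromorphic sections of $E$. It is generated by global sections, so $\deg\Nc\ge0$.

Filter $\Nc$ by its intersections with the $E_{\le a}$. By Lemma \ref{lem est}, the $a$-th graded piece is a subsheaf of $N^a\cap\bar E^a$ of the same rank. By Lemma \ref{lem pardeg} and Proposition \ref{prop degree},
\[
0\le\deg\Nc\le\sum_a\deg(N^a\cap\bar E^a)=\on{pardeg}(\on{gr}N)\le0 .
\]
So equality holds, and the smooth subbundle $\on{gr}N\subset\bigoplus_aH^a=\Vc$ is flat along general $z_1$-lines. By $S_n$-invariance it is flat in all coordinate directions on a Zariski open subset of $U$. It is $G$-invariant, so it defines a nonzero local subsystem of $M^\iota$ on a Zariski open subset of $\Cc$. Since $M^\iota$ is simple, $\on{gr}N=E$.

Thus $\bar g$ is generically an isomorphism, and $\det g$ is not divisible by $h$. As $\det g$ is invertible over $\Oc[h^{-1}]$ and $h$ is a prime element of $\Oc$, it is invertible over $\Oc$. Theorem \ref{thm main} is proved. \qed

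\section{Rational flat sections}
\label{sec 6}

In this section the step is $p=\zeta$.

\subsection{Frobenius filtration}

Let $M$ be simple and $k$-admissible. Define the {\it Frobenius filtration} of the qKZ connection by $C_a=\bar g^{-1}(E_{\le a})$. By the uniqueness statements in Lemma \ref{lem vhs} and Theorem \ref{thm main}, it is canonical up to a shift of the index. Theorem \ref{thm intro} gives the following.

\begin{cor}
The subbundles $C_a\subset M\ox\Oc_U$ are invariant under the qKZ connection. The quotient $C_a/C_{a-1}$ is the Hodge bundle $E^a$, and it has a basis of rational flat sections. We have $(\tilde K_m-1)C_a\subset C_{a-1}$, and the induced map $E^a\to E^{a-1}$ is $-k\theta_m$.
\end{cor}

\begin{cor}
\label{cor rat}
The dimension of the space of rational flat sections over $\C(z_1^k,\dots,z_n^k)$ equals the generic rank of $\bigcap_m\ker\theta_m$. The following conditions are equivalent:
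\begin{itemize}
\item[(i)] $\tilde K_m=1$ for all $m$;
\item[(ii)] the qKZ connection has a basis of rational flat sections;
\item[(iii)] the representation $M^\iota$ of $\pi_1(\Cc)$ is unitary.
\end{itemize}
\end{cor}

\begin{proof}
A flat section is fixed by $\si_m^k$, so it is killed by each $\theta_m$. On $\bigcap_m\ker\theta_m$ we have $\si_m=\rho_m$. Galois descent now gives the first statement. It also shows that (i) and (ii) are both equivalent to $\theta=0$.

If $\theta=0$, then each $H^a$ is flat. By simplicity only one $H^a$ is nonzero, so $M^\iota$ is unitary. Conversely, a unitary local system is a variation with a single Hodge type, so $\theta=0$ by the uniqueness in Lemma \ref{lem vhs}.
\end{proof}

For example, let $\tau=\zeta^{\pm1}$. Let $M^\iota$ be one of Wenzl's unitary simple modules \cite{W} of the finite Hecke algebra, with $X_1=1$. Then the qKZ equations for $M$ have a basis of rational solutions.

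\begin{cor}
The image of $\pi_1(\Cc)$ in $\on{GL}(M)$ is finite if and only if $\tilde K_1=\dots=\tilde K_n=1$ for every primitive $k$-th root of unity $\zeta$.
\end{cor}

\begin{proof}
By Corollary \ref{cor rat}, the condition says that all Galois conjugates of $M$ are unitary. This holds if the image is finite.

Conversely, $M$ is a quotient of a module induced from a weight, on which $\pi_1(\Cc)$ acts by matrices over $\Z[\zeta]$. So the traces on $M$ are algebraic integers, and they lie in $\Q(\zeta)$ by (A2). If all conjugates of $M$ are unitary, all conjugates of the traces are bounded by $\dim M$. Then there are only finitely many traces. By Burnside's theorem, an irreducible linear group with finitely many traces is finite.
\end{proof}

\subsection{Laurent-polynomial flat sections}

Let $V\subset(\C^2)^{\ox n}$ be the $n$-dimensional weight subspace with $r_1+\dots+r_n=1$, see Section \ref{sec chain}. As in \cite[Example 6.1]{TV}, assume that
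\[
q^k=1,\qquad q^2=p^c,\qquad\kappa=p^bq^n,\qquad0<c<k,\quad 0\le b<k.
\]
The numbers $c,b$ are denoted there by $m,m'$. Up to a common monomial in $z$, the $j$-th coordinate of the product of the master function and the weight function is $t^b\prod_{i=1}^nP_{ij}(t/z_i)$, where
\[
P_{ij}(u)=
\begin{cases}
\ \prod_{a=1}^{c}(1-p^au/q),&i<j,\\[2pt]
\ u\prod_{a=1}^{c-1}(1-p^au/q),&i=j,\\[2pt]
\ q\prod_{a=0}^{c-1}(1-p^au/q),&i>j.
\end{cases}
\]
Let $Q_l(z)\in V$ be the coefficient of $t^l$ in this product. By \cite[Theorem 6.2]{TV}, the $Q_{kl}$ are flat sections. They vanish unless $1\le l\le d$, where
\[
d=\lfloor(cn+b)/k\rfloor.
\]
When $k$ divides $cn$, we have $d=cn/k$, the rank predicted in \cite{TV}.

\begin{thm}
\label{thm Lau}
\leavevmode
\begin{itemize}
\item[(i)] The sections $Q_k,Q_{2k},\dots,Q_{dk}$ are linearly independent over $\C(z)$.
\item[(ii)] Assume that $2c\ne k$, $\,b\ne0$ and $k\nmid cn+b$. Then $V$ is simple. Its Hodge bundles can be numbered $E^0,E^1$ so that their ranks are $d$ and $n-d$. The sections $Q_{kl}$ span $C_0$ over $\C(z)$. If $d>0$, they form a basis of all rational flat sections over $\C(z_1^k,\dots,z_n^k)$.
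\end{itemize}
\end{thm}

\begin{proof}
(i) Since $c<k$, the $p$-binomial theorem shows that the coefficients of $1,u,\dots,u^c$ in $P_{ij}$ are all nonzero, except for the constant term of $P_{jj}$.

Write $kl-b=c(j_l-1)+e_l$ with $1\le e_l\le c$. Then $1\le j_1<\dots<j_d\le n$. Order the monomials in $z_1^{-1},\dots,z_n^{-1}$ lexicographically. The largest monomial that can occur in $Q_{kl}$ is $(z_1\cdots z_{j_l-1})^{-c}z_{j_l}^{-e_l}$. It occurs in the $j$-th coordinate if and only if $j\le j_l$. So in the coordinates $j_1,\dots,j_d$ the leading coefficients form a triangular matrix with nonzero diagonal.

\smallskip
(ii) Let $\Phi=t^{b/k}\prod_j(t-Z_j)^{c/k}$. Let $\mc P$ be the local system on $\Cc$ formed by the first cohomology of the forms $\Phi\omega$ on $\C^\times\setminus\{Z_1,\dots,Z_n\}$. This is the classical Jordan--Pochhammer system, see \cite[Section 2]{DM}. Under our assumptions it is simple of rank $n$, and $T_i$ acts on it as a complex reflection with eigenvalue $-e^{-2\pi ic/k}=-\iota(\tau)$.

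For $|Z_1|\ll\dots\ll|Z_n|$, the periods behave as $Z_j^{(b+jc)/k}\prod_{i>j}Z_i^{c/k}$, $j=1,\dots,n$, up to integer powers. Flat sections of $\mc P$ are dual to the periods. So the weights of $\mc P$ are the images under $\iota$ of
\[
(1,\dots,1,p^{b+jc},p^c,\dots,p^c),\qquad j=1,\dots,n,
\]
where $p^{b+jc}$ is in the $j$-th place. Multiplied by $q^{-1}$, these are the weights \eqref{weights} of $V$. By (A2), $V^\iota$ is the tensor product of $\mc P$ and a unitary local system of rank one.

The Hodge structure of $\mc P$ has two steps \cite{DM}. The bundle $E^1$ consists of the square-integrable holomorphic forms
\[
\frac{\Phi\,P(t)\,dt}{t\prod_j(t-Z_j)}\,,\qquad\deg P<n-d .
\]
The bundle $E^0$ is dual to the space of forms $\Phi^{-1}\tilde P(t)\,dt$ with $\deg\tilde P<d$. Under this duality, the pairing of $\theta_jP$ with $\tilde P$ is a residue at $t=Z_j$. It is a nonzero multiple of $P(Z_j)\tilde P(Z_j)$.

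If $d>0$, a polynomial $P$ killed by all $\theta_j$ therefore has $n$ roots, so it is zero. Thus $\bigcap_j\ker\theta_j=E^0$, and the remaining claims follow from part (i) and Corollary \ref{cor rat}. If $d=0$, then $C_0=0$ and there is nothing more to prove.
\end{proof}

\begin{thebibliography}{GLQ}

\bibitem[Ch]{Ch} I.~Cherednik, {\it Quantum Knizhnik--Zamolodchikov equations and affine root systems}, Comm. Math. Phys. {\bf150} (1992), 109--136.

\bibitem[D1]{D1} P.~Deligne, {\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. {\bf163}, Springer, 1970.

\bibitem[D2]{D2} P.~Deligne, {\it Un th\'eor\`eme de finitude pour la monodromie}, Progr. Math. {\bf67}, Birkh\"auser, 1987, 1--19.

\bibitem[DM]{DM} P.~Deligne, G.\,D.~Mostow, {\it Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES {\bf63} (1986), 5--89.

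\bibitem[De]{De} Y.~Deng, {\it On the nilpotent orbit theorem of complex variations of Hodge structure}, arXiv:2203.04266.

\bibitem[EV]{EV} P.~Etingof, A.~Varchenko, {\it $p$-curvature of periodic pencils of flat connections}, arXiv:2401.05652.

\bibitem[Go]{Go} P.~Godfard, {\it Hodge structures on conformal blocks}, arXiv:2406.07459.

\bibitem[Gr]{Gr} I.~Grojnowski, {\it Affine $\mathfrak{sl}_p$ controls the representation theory of the symmetric group and related Hecke algebras}, arXiv:math/9907129.

\bibitem[GLQ]{GLQ} M.~Gros, B.~Le Stum, A.~Quir\'os, {\it Twisted divided powers and applications}, arXiv:1711.01907.

\bibitem[Ka]{Ka} M.~Kashiwara, {\it Quasi-unipotent constructible sheaves}, J. Fac. Sci. Univ. Tokyo Sect. IA {\bf28} (1981), 757--773.

\bibitem[Kz]{Kz} N.~Katz, {\it Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. {\bf18} (1972), 1--118.

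\bibitem[Ke]{Ke} K.~Kedlaya, {\it $p$-adic Differential Equations}, Cambridge University Press, 2010.

\bibitem[KS]{KS} P.~Koroteev, A.~Smirnov, {\it Quantum K-theory of quiver varieties at roots of unity}, arXiv:2412.19383.

\bibitem[La]{La} S.~Langton, {\it Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. {\bf101} (1975), 88--110.

\bibitem[Lu]{Lu} G.~Lusztig, {\it Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. {\bf2} (1989), 599--635.

\bibitem[Mo]{Mo} T.~Mochizuki, {\it Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules, I, II}, Mem. Amer. Math. Soc. {\bf185} (2007), nos.~869, 870.

\bibitem[MT]{MT} M.~Morrow, T.~Tsuji, {\it Generalised representations as $q$-connections in integral $p$-adic Hodge theory}, arXiv:2010.04059.

\bibitem[OV]{OV} A.~Ogus, V.~Vologodsky, {\it Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES {\bf106} (2007), 1--138.

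\bibitem[SS]{SS} C.~Sabbah, C.~Schnell, {\it Degenerating complex variations of Hodge structure in dimension one}, arXiv:2206.08166.

\bibitem[S1]{S1} C.~Simpson, {\it Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. {\bf3} (1990), 713--770.

\bibitem[S2]{S2} C.~Simpson, {\it Higgs bundles and local systems}, Publ. Math. IH\'ES {\bf75} (1992), 5--95.

\bibitem[TV]{TV} V.~Tarasov, A.~Varchenko, {\it Monodromy eigenvectors for difference equations with root-of-unity step}, arXiv:2609.17742.

\bibitem[V]{V} A.~Varchenko, {\it Root-of-unity limits of trigonometric qKZ connections}, arXiv:2611.26375.

\bibitem[VV]{VV} A.~Varchenko, V.~Vologodsky, {\it Finding all solutions to the KZ equations in characteristic $p$}, arXiv:2405.05159.

\bibitem[Vz]{Vz} M.~Vazirani, {\it Irreducible modules over the affine Hecke algebra: a strong multiplicity one result}, Ph.D. thesis, University of California, Berkeley, 1999.

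\bibitem[W]{W} H.~Wenzl, {\it Hecke algebras of type $A_n$ and subfactors}, Invent. Math. {\bf92} (1988), 349--383.

\end{thebibliography}

\end{document}
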